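\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Mass}{\mathbf M}
\newcommand{\p}{\mathbf p}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Rea}{\operatorname{Re}}

\title[Intermediate stable norms]{Holomorphic Foliations, Intermediate Stable Norms, and a Problem of Marques, Neves, and Sun}
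\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $d\ge4$ and $n\ge2d+9$, we construct smooth nonflat metrics on $\T^n$ in which every rational $d$-dimensional subtorus has exactly the stable norm that it has in the cubic flat torus. In this range the local rigidity theorem of Marques, Neves, and Sun therefore has no global counterpart, which answers a problem they posed. When $d$ does not divide $n$, the volume can also be prescribed. In the same range, every Euclidean norm on $H_d(\T^n,\R)$ with rational Gram matrix is the stable norm of a smooth metric. The minimizing currents come from holomorphic foliations on the product of a complex curve and two elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}

Marques, Neves, and Sun recently proved that, in codimension at least two, a flat metric on $\T^n=\R^n/\Z^n$ is determined among nearby metrics by the stable norms of its subtori \cite[Theorem 1.1]{MNS}. They left open whether the word ``nearby'' can be removed. Call a $d$-plane $P\subset\R^n$ rational if $P\cap\Z^n$ has rank $d$, and write $T_P=P/(P\cap\Z^n)$. Their problem reads as follows.

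\begin{problem}\label{prob:mns}
Let $g_0$ be a unit-volume flat metric on $\T^n$, and let $1\le d\le n-2$. Suppose that a smooth metric $g$ satisfies
\begin{equation}\label{eq:hyp}
 \|T_P\|_{\st,g}=\Mass_{g_0}(T_P)\qquad\text{for every rational $d$-plane }P.
\end{equation}
Is $g$ isometric to $g_0$?
\end{problem}

The model for this problem is the case of closed geodesics. Bangert \cite{Bangert} proved that a flat metric on $\T^2$ is determined by its stable norm on $H_1$. In any dimension, it follows from the work of Burago and Ivanov \cite{BI} that \eqref{eq:hyp} with $d=1$ forces $\Vol(\T^n,g)\ge\Vol(\T^n,g_0)$, and that equality holds only if $g$ is flat.

Hypersurfaces behave differently. Marques, Neves, and Sun \cite{MNS} and, independently, Nguyen \cite{Nguyen} found nonflat metrics on $\T^3$, arbitrarily close to a flat one, with the same stable norm on $H_2$. Their metrics are loops of flat two-tori, and the stable norm is computed by calibrations. By the local rigidity theorem, no such small deformation exists when $d\le n-2$.

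Far from the flat metrics, the standard way to prescribe a stable norm goes back to Hedlund \cite{Hedlund}: one makes the metric very large away from finitely many chosen cycles. Babenko and Balacheff \cite{BB} and Jotz \cite{Jotz} realized in this way every centrally symmetric rational polytope as a stable unit ball in $H_1$, in dimension at least three. A polytope cannot satisfy \eqref{eq:hyp}, because that condition places a whole Grassmannian on the unit sphere of the stable norm. We therefore need a curved piece of sphere, of large dimension, whose minimizers all lie in a submanifold of small dimension.

\subsection{Main results}

We say that a flat metric on $\T^n$, or a Euclidean norm on $H_d(\T^n,\R)$, is \emph{rational} if its Gram matrix in an integral basis is a real multiple of a rational matrix. The cubic metric is rational, and the rational metrics are dense among the unit-volume flat metrics.

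\begin{theorem}\label{thm:main}
Let $d\ge4$ and $n\ge2d+9$. Let $g_0$ be a rational flat metric on $\T^n$, and let $\varepsilon>0$. There is a smooth nonflat metric $g$ on $\T^n$ that satisfies \eqref{eq:hyp} and
\begin{equation}\label{eq:close}
 (1+\varepsilon)^{-1}\|w\|_{\st,g_0}\le\|w\|_{\st,g}\le\|w\|_{\st,g_0}
 \qquad\text{for all }w\in H_d(\T^n,\R).
\end{equation}
If $d$ does not divide $n$, then $\Vol(\T^n,g)$ can be any prescribed positive number.
\end{theorem}

\begin{corollary}\label{cor:answer}
Problem~\ref{prob:mns} has a negative answer for every $d\ge4$ and $n\ge2d+9$. If moreover $d\nmid n$, the answer remains negative under the additional hypothesis $\Vol(\T^n,g)=1$.
\end{corollary}

The first case covered is $d=4$, $n=17$. The second sentence of the corollary shows that the volume rigidity known for $d=1$ does not extend to these degrees.

Condition \eqref{eq:hyp} involves only the simple vectors of $H_d(\T^n,\R)=\Lambda^d\R^n$. On these, the flat stable norm agrees with the Euclidean norm of the exterior power. Our second result shows that this Euclidean norm is itself a stable norm.

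\begin{theorem}\label{thm:euclid}
Let $d\ge4$ and $n\ge2d+9$. Every rational Euclidean norm on $H_d(\T^n,\R)$ is the stable norm of a smooth metric on $\T^n$. If $d\nmid n$, the volume can be prescribed arbitrarily.
\end{theorem}

Both theorems rest on the fact that the area of a holomorphic graph is an exactly quadratic function of its derivative. A curve of high genus has many holomorphic one-forms, so the graphs of their primitives give a quadratic form in arbitrarily many variables on a manifold of fixed dimension. We take an envelope over a path of flat metrics on the target to turn this quadratic form into a cap of a round sphere. A bundle construction then identifies the cap with any prescribed small cap in $H_d(\T^n,\R)$ with rational center. Finally, we embed finitely many of these models disjointly in $\T^n$. As in \cite{MNS,Nguyen}, the metrics of the path are placed on parallel slices.

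\subsection{Open questions}

We do not settle Problem~\ref{prob:mns} for $d\le3$, for $n<2d+9$, or for irrational $g_0$. The bundle construction needs fibers of dimension $d-2\ge2$, and the bound on $n$ comes from general position.

\begin{question}
Does \eqref{eq:hyp} force flatness when $d=2$, or when $d=n-2\ge2$?
\end{question}

On classes that are not simple, we obtain only the approximate equality \eqref{eq:close}. We also make no claim about least areas of integral cycles.

\begin{question}
Can a smooth nonflat metric satisfy \eqref{eq:close} with $\varepsilon=0$ for some $2\le d\le n-2$?
\end{question}

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:cap} produces the spherical cap in degree two, and Section~\ref{sec:bundle} lifts it to degree $d$. Section~\ref{sec:extension} extends metrics and calibrations to $\T^n$ with control of the volume. The theorems are proved in Section~\ref{sec:proof}.

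\section{Stable norms, Hermitian forms, and calibrations}\label{sec:prelim}

Let $(M,g)$ be a closed Riemannian manifold. The comass of a $d$-form is its supremum on unit simple $d$-vectors. The mass $\Mass_g(T)$ of a $d$-current is its supremum on smooth forms of comass at most one. For $w\in H_d(M,\R)$ we put
\[
 \|w\|_{\st,g}=\inf\{\Mass_g(T):\partial T=0,\ [T]=w\}.
\]
By Federer \cite{Federer}, the infimum over real Lipschitz cycles is the same. We write $B_g$ for the closed unit ball of this norm. If a class $\phi\in H^d(M,\R)$ has a closed representative of comass at most one, then
\begin{equation}\label{eq:calibration}
 \phi(w)\le\|w\|_{\st,g}\qquad\text{for all }w\in H_d(M,\R).
\end{equation}
This is the calibration inequality; see \cite{HL}.

Let $g_0$ be a flat metric on $\T^n$, and let $G\subset\Lambda^d\R^n$ be the set of unit simple $d$-vectors. Then
\begin{equation}\label{eq:flatball}
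 B_{g_0}=\conv G.
\end{equation}
Indeed, the subtori and the density of rational planes give $G\subset B_{g_0}$. The opposite inclusion follows by applying \eqref{eq:calibration} to constant forms.

On a complex manifold we identify a real $(1,1)$-form $\Phi$ with the Hermitian form $v\mapsto\Phi(v,Jv)$. For $(1,0)$-forms $\eta,\zeta$ we accordingly write
\[
 |\eta|^2=\tfrac i2\,\eta\wedge\bar\eta,\qquad
 \Rea(\eta\bar\zeta)=\tfrac i4\,(\eta\wedge\bar\zeta+\zeta\wedge\bar\eta).
\]
Inequalities between such forms are inequalities of Hermitian forms. A positive form is also regarded as a Riemannian metric.

\begin{lemma}\label{lem:hermitian}
Let $H$ and $\Phi$ be real $(1,1)$-forms with $H>0$ and $-H\le\Phi\le H$. Then $\Phi$ has comass at most one for the metric $H$.
\end{lemma}

\begin{proof}
At each point, a suitable $H$-unitary frame gives $\Phi=\sum_j\mu_je^{2j-1}\wedge e^{2j}$ with $|\mu_j|\le1$. Hence $\Phi(u,v)=\langle Su,v\rangle$ for an operator $S$ of norm at most one.
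\end{proof}

A family of forms on a closed manifold will be called \emph{bounded} if it is bounded in every $C^l$ norm.

\section{A spherical cap on a complex threefold}\label{sec:cap}

Fix an integer $m\ge2$ and a rational number $\delta$ with $0<\delta\le1/(4m)$. Put $c=1-\delta$ and $E=\C/(\Z+i\Z)$.

\subsection{The threefold}

Let $w_1,\dots,w_m$ be the coordinates of $E^m$. For $p\in\R^m$ put $\eta_p=\sum_jp_j\,dw_j$, and let $\omega=\frac1m\sum_j|dw_j|^2$.

\begin{lemma}\label{lem:curve}
There is a smooth compact connected complex curve $C\subset E^m$ such that, for every unit vector $q\in\R^m$, the form $\omega-|\eta_q|^2$ is exact on $C$. Moreover, $|\eta_q|^2\le m\omega$.
\end{lemma}

\begin{proof}
A positive multiple of $[\omega]$ is the hyperplane class of a projective embedding of $E^m$. By the theorems of Bertini and Lefschetz \cite[Chapter 1]{GH}, the intersection $C$ of $m-1$ general hyperplane sections is smooth and connected. It is Poincar\'e dual to a multiple of $\omega^{m-1}$. The constant Hermitian forms $\omega$ and $|\eta_q|^2$ have the same trace, so $(\omega-|\eta_q|^2)\wedge\omega^{m-1}=0$. Thus $\omega-|\eta_q|^2$ has integral zero over $C$. The last assertion is the Cauchy--Schwarz inequality.
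\end{proof}

Let
\[
 Y=C\times E\times E,
\]
with coordinates $z,w$ on the last two factors. For $\p=(p_0,p)\in\R\times\R^m$ define the closed two-form
\begin{equation}\label{eq:Psi}
 \Psi(\p)=p_0\bigl(c\,\omega+|dz|^2\bigr)+\Rea\bigl(\eta_p\,\overline{dw}\bigr).
\end{equation}
It is linear in $\p$. For rational $\p$ it is a rational combination of products of two closed one-forms with integral periods.

\begin{proposition}\label{prop:cap}
There are a number $a_*\in(0,1)$, a smooth path of metrics $H_t$ on $Y$, $0\le t\le1$, and a bounded family of closed two-forms $\Phi_\p$, $|\p|=1$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The form $\Phi_\p$ is cohomologous to $\Psi(\p)$ and has comass at most one for every $H_t$.
\item If $|\p|=1$ and $a_*<p_0<1$, there is a closed two-current $T$ with
$\Mass_{H_{p_0}}(T)=T(\Phi_\p)=1$.
\item For all $\p$ and $t$, the $H_t$-comass of $\Psi(\p)$ is at most $|p_0|+\sqrt{m\delta}\,|p|$.
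\end{enumerate}
\end{proposition}

The rest of this section is the proof.

\subsection{The path of metrics}

On $[0,1]$ consider
\[
 \mu_0(a)=\frac{1-a^2}{4(1-ca)}.
\]
It satisfies
\[
 \mu_0(1)=0,\qquad \mu_0'(1)=-\frac1{2\delta},\qquad
 \mu_0''(a)=-\frac{1-c^2}{2(1-ca)^3}<0.
\]
Choose $a_*\in(0,1)$ and a smooth function $\vartheta:[0,1]\to(0,1]$, equal to one on $[a_*,1]$, such that $\int_0^1\vartheta|\mu_0''|\le1/(4\delta)$. Define $\mu$ by
\[
 \mu''=\vartheta\mu_0'',\qquad \mu(1)=0,\qquad\mu'(1)=-\frac1{2\delta}.
\]
Then $\mu''\le-2c_1$ for some $c_1>0$, and $-1/(2\delta)\le\mu'\le-1/(4\delta)$. The difference $\mu-\mu_0$ is convex and vanishes on $[a_*,1]$. Consequently,
\begin{equation}\label{eq:mu}
 \mu(a)\ge\mu_0(a),\qquad \mu(a)\ge\frac{1-a}{4\delta}.
\end{equation}
The function $\lambda(a)=(1-a^2)/(4\mu(a))$ extends smoothly to $a=1$ with value $\delta$. By \eqref{eq:mu},
\begin{equation}\label{eq:lambda}
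 0<\lambda(a)\le2\delta,\qquad ca+\lambda(a)\le1,
\end{equation}
and the last inequality is an equality on $[a_*,1]$.

Set
\[
 Q_a=a|dz|^2+\mu(a)|dw|^2,\qquad
 \sigma_t=\sqrt{-\mu'(t)},\qquad \zeta_t=dz-\sigma_t\,dw.
\]
For $a,t\in[0,1]$, the concavity of $\mu$ gives
\begin{align*}
 Q_a-Q_t
 &\le(a-t)\bigl(|dz|^2-\sigma_t^2|dw|^2\bigr)-c_1(a-t)^2|dw|^2\\
 &=(a-t)|\zeta_t|^2+2\sigma_t(a-t)\Rea\bigl(\zeta_t\overline{dw}\bigr)-c_1(a-t)^2|dw|^2\\
 &\le\bigl(1+\sigma_t^2/c_1\bigr)|\zeta_t|^2.
\end{align*}
We define
\[
 h_t=Q_t+\bigl(1+\sigma_t^2/c_1\bigr)|\zeta_t|^2,\qquad H_t=\omega+h_t,
\]
so that
\begin{equation}\label{eq:envelope}
 Q_a\le h_t\qquad\text{for all }a,t\in[0,1].
\end{equation}
The cases $a=1$ and $a=0$ give
\begin{equation}\label{eq:thin}
 |dz|^2\le h_t,\qquad |dw|^2\le4\delta\,h_t.
\end{equation}
In particular, $h_t$ is a flat metric on $E\times E$, and $H_t$ is a K\"ahler metric on $Y$.

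By \eqref{eq:thin}, we have $0\le c\,\omega+|dz|^2\le H_t$. Lemma~\ref{lem:curve}, \eqref{eq:thin}, and the inequality of arithmetic and geometric means give
\[
 \pm\Rea\bigl(\eta_p\overline{dw}\bigr)\le\sqrt{m\delta}\,|p|\,(\omega+h_t).
\]
Part (iii) now follows from Lemma~\ref{lem:hermitian}.

\subsection{The calibrations}

Let $|\p|=1$ and $p_0\ge0$. Write $\p=(a,bq)$, where $b=\sqrt{1-a^2}$ and $|q|=1$; if $b=0$, choose any $q$. With $\lambda=\lambda(a)$, put
\begin{equation}\label{eq:Phi}
 \Phi_\p=\Psi(\p)+\lambda\bigl(\omega-|\eta_q|^2\bigr).
\end{equation}
For $p_0<0$, put $\Phi_\p=-\Phi_{-\p}$. This family is bounded, and $[\Phi_\p]=[\Psi(\p)]$ by Lemma~\ref{lem:curve}. It suffices to estimate the comass when $p_0\ge0$.

Since $b^2=4\lambda\mu(a)$, completing the square yields
\begin{equation}\label{eq:square}
 \Phi_\p=(ca+\lambda)\,\omega+Q_a-\lambda\Bigl|\eta_q-\frac b{2\lambda}\,dw\Bigr|^2.
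\end{equation}
By \eqref{eq:lambda} and \eqref{eq:envelope}, it follows that $\Phi_\p\le H_t$. In the other direction,
\[
 \lambda\Bigl|\eta_q-\frac b{2\lambda}\,dw\Bigr|^2\le2\lambda|\eta_q|^2+2\mu(a)|dw|^2.
\]
Therefore
\[
 \Phi_\p\ge-2\lambda|\eta_q|^2-\mu(a)|dw|^2\ge-4m\delta\,\omega-Q_a\ge-H_t.
\]
Lemma~\ref{lem:hermitian} gives (i).

\subsection{The calibrated foliations}

Suppose that $a_*<a<1$, so that $b>0$. The closed holomorphic one-forms
\[
 \zeta=\eta_q-\frac b{2\lambda}\,dw\qquad\text{and}\qquad\zeta_a=dz-\sigma_a\,dw
\]
are independent at every point. Their common kernel defines a foliation of $Y$ by complex curves. Since $ca+\lambda=1$, formula \eqref{eq:square} shows that on each leaf
\[
 \Phi_\p=\omega+Q_a=\omega+h_a=H_a.
\]
Thus $\Phi_\p$ restricts to the $H_a$-area form of the leaves. The current
\[
 T(\alpha)=\int_Y|\zeta|^2\wedge|\zeta_a|^2\wedge\alpha
\]
is closed. It is obtained by evaluating $\alpha$ on the unit tangent two-vector of the foliation and integrating against a smooth positive measure. Hence $T(\Phi_\p)=\Mass_{H_a}(T)>0$. Dividing $T$ by its mass proves (ii) and completes the proof of Proposition~\ref{prop:cap}.\qed

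\section{From degree two to degree $d$}\label{sec:bundle}

Let $d\ge4$ and $k=d-2$. We need a map to $\T^n$ whose effect on $d$-dimensional cohomology is prescribed. Since a map to a torus is determined up to homotopy by its effect in degree one, we first enlarge $Y$ to a fiber bundle. When $k=2$, the monodromy below consists of nested bounding pair maps, as in the work of Church and Farb \cite{CF} on higher Johnson invariants.

\begin{lemma}\label{lem:bundle}
Let $\psi:H^d(\T^n,\R)\to H^2(Y,\R)$ be a linear map that sends rational classes to rational combinations of products of two classes in $H^1(Y,\Z)$. There are a smooth bundle $\pi:Z\to Y$ with closed, connected, oriented $k$-dimensional fibers, a smooth map $f:Z\to\T^n$, and a closed $k$-form $\Theta$ on $Z$ with positive fiber integral, such that
\begin{equation}\label{eq:cup}
 f^*\phi=\pi^*\psi(\phi)\smile[\Theta]\qquad\text{for all }\phi\in H^d(\T^n,\R).
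\end{equation}
\end{lemma}

\begin{proof}
For some positive integer $R$ we can write
\begin{equation}\label{eq:decompose}
 R\,\psi(\phi)=\sum_{j=1}^J\phi(\xi_j)\,\alpha_j\smile\alpha_j',
\end{equation}
where $\alpha_j,\alpha_j'\in H^1(Y,\Z)$ and
$\xi_j=u_j\wedge u_j'\wedge v_{j1}\wedge\dots\wedge v_{jk}$
is a product of standard basis vectors of $\Z^n$. We build a bundle over $\T^{2J}$ and pull it back to $Y$.

\smallskip
\emph{The fiber.} Let $\chi:\R/\Z\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1/2$. The shear
\[
 \tau(x)=(x_1+\chi(x_2),x_2,\dots,x_k)
\]
of $\T^k$ is the identity near the points $o=0$ and $o'=(0,\frac12,0,\dots,0)$. Cut off the coordinate $x_1$ inside small neighborhoods of these points on which $\chi(x_2)$ is constant. This gives a smooth map $h:\T^k\to\R/\Z$ that vanishes near $o$ and $o'$ and satisfies
\begin{equation}\label{eq:shear}
 h\circ\tau=h+\chi(x_2)\pmod1.
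\end{equation}
Fix also a smooth map $\kappa:\T^k\to\T^k$ of degree one that vanishes near $o$.

For each $j$ take three copies $N_j,N_j',N_j''$ of $\T^k$. Form an oriented connected sum $N$ of all these tori with one sphere $S^k$, using very small balls, as follows. Attach $N_j$ at its point $o$ to the sphere. Attach $N_j'$ at its point $o$ to the point $o'$ of $N_j$. Attach $N_j''$ at its point $o$ to the point $o'$ of $N_j'$.

Let $\tau_j$ and $\tau_j'$ be the diffeomorphisms of $N$ that act as $\tau$ on $N_j$ and on $N_j'$, respectively, and as the identity elsewhere. These $2J$ maps commute and preserve the orientation. Define smooth functions $\chi_j,\chi_j'$ on $N$ and a smooth map $f_0:N\to\T^n$ by the table
\[
\begin{array}{c|ccc}
 & N_j & N_j' & N_j''\\ \hline
 \chi_j & \chi(x_2) & 1 & 1\\
 \chi_j' & 0 & \chi(x_2) & 1\\
 f_0 & h\,u_j & h\,u_j' & \sum_i\kappa_i\,v_{ji}
\end{array}
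\]
All three vanish on the sphere, and $\chi_j,\chi_j'$ vanish on the tori with index different from $j$. The functions $\chi_j,\chi_j'$ are invariant under all the shears. By \eqref{eq:shear}, we have in $\T^n$
\[
 f_0\circ\tau_j=f_0+\chi_ju_j,\qquad f_0\circ\tau_j'=f_0+\chi_j'u_j'.
\]

\smallskip
\emph{The bundle and the map.} Let $y_j,y_j'$ be the coordinates of $\R^{2J}$. Let $\Z^{2J}$ act on $\R^{2J}\times N$ with generators $D_j,D_j'$. Here $D_j$ adds one to $y_j$ and applies $\tau_j^{-1}$ to $N$, while $D_j'$ adds one to $y_j'$ and applies $(\tau_j')^{-1}$. The quotient $Z_0$ is a bundle over $\T^{2J}$ with fiber $N$. The map
\[
 f(y,x)=f_0(x)+\sum_j\bigl(y_j\chi_j(x)u_j+y_j'\chi_j'(x)u_j'\bigr)
\]
is invariant under the action, so it descends to $Z_0$.

Represent $\phi$ by a constant form. Over the sphere and over $N_j$ and $N_j'$, the map $f$ has rank at most two, so $f^*\phi=0$ there. Over $N_j''$ it equals $y_ju_j+y_j'u_j'+\sum_i\kappa_iv_{ji}$. Hence
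\begin{equation}\label{eq:pullback}
 f^*\phi=\sum_j\phi(\xi_j)\,dy_j\wedge dy_j'\wedge\rho_j,
\end{equation}
where $\rho_j=\kappa^*(dx_1\wedge\dots\wedge dx_k)$ is supported in $N_j''$ and has integral one. Let $\rho_0$ be a $k$-form of integral one supported in the interior of the spherical part of $N$. The forms $\rho_0,\rho_j$ are invariant under the shears and define closed forms on $Z_0$.

\smallskip
\emph{The cohomology class.} Let $U_j\subset N$ be the interior of the union of the spherical part with $N_j$, $N_j'$, and $N_j''$. It is connected, so $\rho_j-\rho_0=d\gamma_j$ for a form $\gamma_j$ compactly supported in $U_j$. Choose $\beta\in C_c^\infty(\R^2)$ whose integer translates sum to one, and set
\[
 \Gamma_j=\sum_{l,l'\in\Z}\bigl(D_j^l(D_j')^{l'}\bigr)^*\bigl(\beta(y_j,y_j')\,\gamma_j\bigr).
\]
The sum is locally finite and is invariant under $D_j$ and $D_j'$. It is also invariant under the other generators, which fix $y_j$, $y_j'$, and every point of $U_j$. Thus $\Gamma_j$ descends to $Z_0$. The derivatives of $\beta$ disappear after multiplication by $dy_j\wedge dy_j'$, and so
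\[
 d\bigl(dy_j\wedge dy_j'\wedge\Gamma_j\bigr)=dy_j\wedge dy_j'\wedge(\rho_j-\rho_0).
\]
In cohomology, we may therefore replace every $\rho_j$ in \eqref{eq:pullback} by $\rho_0$.

Choose a smooth map $Y\to\T^{2J}$ that pulls $[dy_j],[dy_j']$ back to $\alpha_j,\alpha_j'$. Let $Z$ be the pullback of $Z_0$, with the induced map $f$, and let $\Theta$ be the pullback of $R\rho_0$. Then \eqref{eq:decompose} gives \eqref{eq:cup}.
\end{proof}

Next we lift calibrations and currents from $Y$ to $Z$. The choice of horizontal distribution is the one used by Sullivan \cite{Sullivan} for taut foliations.

\begin{lemma}\label{lem:lift}
Let $\pi:Z\to Y$ and $\Theta$ be as above, and let $H_t$, $0\le t\le1$, be a smooth path of metrics on $Y$. After adding an exact form to $\Theta$, we can find a smooth path of metrics $G_t$ on $Z$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
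\item If a two-form $\Phi$ has $H_t$-comass at most one, then $\pi^*\Phi\wedge\Theta$ has $G_t$-comass at most one.
\item Every closed two-current $T$ on $Y$ determines a closed $d$-current $\widehat T$ on $Z$ such that $\Mass_{G_t}(\widehat T)\le\Mass_{H_t}(T)$ and $\widehat T(\pi^*\Phi\wedge\Theta)=T(\Phi)$ for all $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be the fiber integral of $\Theta$. Choose a metric $g_{\mathcal V}$ on the vertical bundle $\mathcal V$ for which each fiber has volume $R$. The fibers are connected, so their volume forms differ from the restrictions of $\Theta$ by exact forms. Local trivializations and a partition of unity on $Y$ give a smooth family of primitives. We extend this family to a form on $Z$ and add its differential to $\Theta$. Then $\Theta$ restricts to the volume form of every fiber.

The map $TZ\to\Lambda^{k-1}\mathcal V^*$, $v\mapsto(\iota_v\Theta)|_{\mathcal V}$, is an isomorphism on $\mathcal V$. Its kernel $\mathcal H$ is thus a complement of $\mathcal V$, and we call it horizontal. For $L\ge1$, give $\mathcal H\oplus\mathcal V$ the orthogonal sum metric
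\[
 G_{t,L}=L^2\pi^*H_t\oplus g_{\mathcal V}.
\]
We claim that $\Omega=L^2\pi^*\Phi\wedge\Theta$ has $G_{t,L}$-comass at most one if $L$ is large.

Since $\mathcal V$ has rank $d-2$, every $d$-plane has an orthonormal basis
\[
 e_1,\ e_2,\ v_1+h_1,\ \dots,\ v_k+h_k,
\]
with $e_1,e_2,h_i$ horizontal and $v_i$ vertical. Put $s=\max_i|h_i|\le1$, and expand the value of $\Omega$ on this basis by multilinearity. The term containing no $h_i$ is at most $\prod_i|v_i|\le\sqrt{1-s^2}$ in absolute value. In a term containing exactly $l$ of the $h_i$, the form $\Theta$ receives exactly $l$ horizontal arguments. Such a term vanishes for $l=1$, by the definition of $\mathcal H$, and is $O(L^{-l}s^l)$ for $l\ge2$. The total is therefore at most
\[
 1-\tfrac12s^2+C_0L^{-2}s^2,
\]
where $C_0$ is independent of $t$, $L$, $\Phi$, and the plane. This proves the claim for $L^2\ge2C_0$.

Fix such an $L$ and put $G_t=L^{-4/d}G_{t,L}$. This rescaling divides $d$-volumes by $L^2$, and (i) follows. The horizontal lift of an $H_t$-unit simple two-vector, multiplied by the $g_{\mathcal V}$-unit vertical $k$-vector, has $G_t$-norm one. Hence integration $\pi_*$ along the fibers increases comass by a factor of at most $R$. The current $\widehat T(\Omega)=R^{-1}T(\pi_*\Omega)$ satisfies (ii).
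\end{proof}

\section{Extension to the torus and control of the volume}\label{sec:extension}

To make the volume small, we pull the calibrations back from a complex of dimension less than $n$. This device comes from the theory of systolic freedom; see \cite{BK,KS}.

\begin{lemma}\label{lem:compress}
Let $2\le d<n$. There are an open subset $\mathcal O$ of a Euclidean space and a smooth map $F:\T^n\to\mathcal O$ such that $F^*:H^d(\mathcal O,\R)\to H^d(\T^n,\R)$ is onto. If $d\nmid n$, then $F$ can be chosen to have rank less than $n$ everywhere.
\end{lemma}

\begin{proof}
For the first statement, take an embedding and a tubular neighborhood. Suppose now that $d\nmid n$. Let $X$ be a CW model of the product of $\binom nd$ copies of $K(\Z,d)$, and let $F_0:\T^n\to X$ classify a basis of $H^d(\T^n,\Z)$. The rational cohomology ring of $X$ is generated in degree $d$, so $(F_0)_*[\T^n]$ is a torsion class. Precompose $F_0$ with multiplication by its order. Then $(F_0)_*[\T^n]=0$, and $F_0^*$ is still onto in real cohomology of degree $d$.

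Let $X'$ be the $(n-1)$-skeleton of $X$. It is simply connected, and the pair $(X,X')$ is $(n-1)$-connected. The only obstruction to deforming $F_0$ into $X'$ lies in
\[
 H^n\bigl(\T^n,\pi_n(X,X')\bigr)\cong\pi_n(X,X')\cong H_n(X,X';\Z),
\]
where we evaluate on $[\T^n]$ and apply the relative Hurewicz theorem. Under these isomorphisms, the obstruction is the image of $(F_0)_*[\T^n]$, so it vanishes. We may thus assume that $F_0$ maps into a finite CW complex of dimension less than $n$. Replace this complex by a homotopy equivalent finite simplicial complex $X''$ of the same dimension \cite[Theorem 2C.5]{Hatcher}, linearly embedded in a Euclidean space.

Take a smooth partition of unity $\{\beta_v\}$ subordinate to the preimages of the open stars of the vertices $v$ of $X''$, and put $F=\sum_v\beta_vv$. The point $F(x)$ lies in the smallest simplex containing $F_0(x)$, so $F$ is homotopic to $F_0$ in $X''$. Its image contains no $n$-dimensional submanifold, so its rank is less than $n$. Finally, let $\mathcal O$ be a neighborhood that retracts onto $X''$.
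\end{proof}

The next proposition is a version of the construction in \cite{Hedlund,BB,Jotz} for a path of metrics and a family of calibrations.

\begin{proposition}\label{prop:extension}
Let $d\ge2$, and let $Z\subset\T^n$ be a closed submanifold, not necessarily connected, with $d\le\dim Z<n/2$. Let $G_t$, $0\le t\le1$, be a smooth path of metrics on $Z$, and let $\mathcal K\subset H^d(\T^n,\R)$ be bounded. Suppose that the classes $\phi|_Z$, $\phi\in\mathcal K$, are represented by a bounded family of closed forms $\Omega_\phi$ that have comass at most one for every $G_t$.

Then there are a smooth metric $g$ on $\T^n$ and a nonempty open set $W\subset\T^n$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item for each $t$, the inclusion of $Z$ is homotopic to an embedding that pulls $g$ back to $G_t$;
\item each $\phi\in\mathcal K$ has a closed representative whose comass is at most one everywhere and at most $1/2$ on $W$.
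\end{enumerate}
If $d\nmid n$, the volume of $g$ can be any prescribed positive number.
\end{proposition}

\begin{proof}
Identify a tubular neighborhood of $Z$ with the total space of its normal bundle, and let $r$ be the projection onto $Z$. The rank of this bundle exceeds $\dim Z$, so it splits orthogonally as $\R\oplus\nu$. Let $s$ be the coordinate on the trivial summand, and let $\varrho$ be the squared length of the normal vector. For $j=2,3,4$, choose a smooth function $\chi_j=\chi_j(\varrho)$ with values in $[0,1]$, equal to one on $\{\varrho\le j\}$ and to zero outside $\{\varrho<j+1\}$. Extend it by zero to $\T^n$. Let $W=\T^n\setminus\{\varrho\le3\}$.

\smallskip
\emph{The forms.} Take $F$ from Lemma~\ref{lem:compress}. After precomposing it with a smooth map homotopic to the identity that collapses the normal discs $\{\varrho\le5\}$, we may assume that $F=F\circ r$ on $\{\varrho\le5\}$. Choose closed forms $\alpha_\phi$ on $\mathcal O$, linear in $\phi$, with $[F^*\alpha_\phi]=\phi$. By Hodge theory on $Z$,
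\[
 \Omega_\phi=(F^*\alpha_\phi)|_Z+d\gamma_\phi
\]
for a bounded family $\gamma_\phi$. The form
\[
 \widetilde\Omega_\phi=F^*\alpha_\phi+d(\chi_3\,r^*\gamma_\phi)
\]
represents $\phi$ and equals $r^*\Omega_\phi$ on $\{\varrho\le3\}$. Consider the positive semidefinite tensor
\[
 S=F^*g_{\mathrm{eucl}}+\chi_4\,(r^*G_0+d\varrho^2).
\]
There is a constant $C_1$ such that, for all $\phi\in\mathcal K$,
\begin{equation}\label{eq:dominate}
 |\widetilde\Omega_\phi(v_1,\dots,v_d)|\le C_1\prod_{i=1}^dS(v_i,v_i)^{1/2}.
\end{equation}

\smallskip
\emph{The metric.} Put $t(s)=\sin^2(\pi s/2)$, choose $L$ with $C_1L^{-d/2}\le1/2$, and set
\[
 g^\circ=\chi_3\,r^*G_{t(s)}+L(1-\chi_2)S.
\]
Every metric $g\ge g^\circ$ satisfies (ii). On $W$ this follows from \eqref{eq:dominate}. On $\{\varrho\le3\}$ it follows because $dr$ does not increase lengths from $g$ to $G_{t(s)}$.

Choose a linear connection on $\R\oplus\nu$ that preserves the splitting and is trivial on the first summand. Let $g_\perp$ be the fiber metric, extended by zero on the horizontal spaces of this connection. Fix any metric $g_1$ on $\T^n$, and for $u>0$ put
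\[
 g=g^\circ+u\bigl(\chi_3\,g_\perp+(1-\chi_2)g_1\bigr).
\]
This tensor is positive definite where $\chi_2<1$. Where $\chi_2=1$ it equals $r^*G_{t(s)}+ug_\perp$, which is also positive definite. For $0\le s\le1$, the constant section $(s,0)$ of $\R\oplus\nu$ is horizontal and lies in $\{\varrho\le1\}$. It therefore pulls $g$ back to $G_{t(s)}$, which proves (i).

\smallskip
\emph{The volume.} The volume of $g$ is continuous in $u$ and tends to infinity with $u$. Suppose that $d\nmid n$. On $\{\varrho\le5\}$, the tensor $g^\circ$ vanishes on $\ker dr\cap\ker d\varrho$, so its rank is at most $\dim Z+1<n$. Elsewhere it equals $LF^*g_{\mathrm{eucl}}$, whose rank is also less than $n$. Hence the volume tends to zero as $u\to0$, and it takes every positive value.
\end{proof}

\section{The counterexamples and the Euclidean stable norm}\label{sec:proof}

Theorems~\ref{thm:main} and~\ref{thm:euclid} are special cases of the following statement.

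\begin{theorem}\label{thm:general}
Let $d\ge4$ and $n\ge2d+9$. Let $|\cdot|$ be a rational Euclidean norm on $V=H_d(\T^n,\R)$, with closed unit ball $B$. Let $A=-A$ be a compact subset of $\partial B$ that spans $V$, and let $\varepsilon>0$. There is a smooth nonflat metric $g$ on $\T^n$ such that
\begin{equation}\label{eq:sandwich}
 \conv A\ \subset\ B_g\ \subset\ B\cap(1+\varepsilon)\conv A.
\end{equation}
If $d\nmid n$, the volume of $g$ can be any prescribed positive number.
\end{theorem}

\begin{proof}
The statement is invariant under scaling. We may thus assume that the Gram matrix is rational and that some integral class has norm one. Stereographic projection from this class shows that the rational points are dense in $\partial B$. We denote the dual norm on $V^*=H^d(\T^n,\R)$ also by $|\cdot|$. Since $A$ spans $V$, the set
\[
 A^\circ=\{\phi\in V^*:|\phi(\xi)|\le1\text{ for all }\xi\in A\}
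\]
lies in a ball of some radius $R_0$.

Put $m=4(\dim V-1)$. Choose a rational $\delta$ with $0<\delta\le1/(4m)$ and $\sqrt{m\delta}\,R_0\le\varepsilon/2$, and apply Proposition~\ref{prop:cap}. By compactness, there is a finite set $\mathcal E$ of rational points of $\partial B$, each within distance $\varepsilon/(2R_0)$ of $A$, such that
\begin{equation}\label{eq:cover}
 A\subset\bigcup_{e\in\mathcal E}\{\xi:a_*<\langle\xi,e\rangle<1\}.
\end{equation}

\smallskip
\emph{One model for each cap.} Fix $e\in\mathcal E$, and choose an orthogonal basis $\{b_i\}$ of $e^\perp$ consisting of rational vectors. Then
\[
 |\phi|^2=\phi(e)^2+\sum_i|b_i|^{-2}\phi(b_i)^2.
\]
Each $|b_i|^{-2}$ is a sum of four rational squares. We thus obtain a linear isometric embedding
\[
 \iota_e:V^*\longrightarrow\R\times\R^m,
\]
defined over $\Q$, whose first component is $\phi(e)$. The map $\phi\mapsto[\Psi(\iota_e\phi)]$ satisfies the hypothesis of Lemma~\ref{lem:bundle}. That lemma and Lemma~\ref{lem:lift} give a bundle $\pi_e:Z_e\to Y$, a map $f_e:Z_e\to\T^n$, a form $\Theta_e$, and a path of metrics on $Z_e$.

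Let $Z$ be the disjoint union of the $Z_e$, with the resulting path of metrics $G_t$. Its dimension is $6+(d-2)=d+4$. Since $n\ge2\dim Z+1$, the union of the maps $f_e$ is homotopic to an embedding, by general position. We regard $Z$ as a submanifold of $\T^n$.

\smallskip
\emph{The upper inclusion.} For $|\phi|=1$, the class $\phi|_{Z_e}$ is represented by
\begin{equation}\label{eq:finalform}
 \pi_e^*\Phi_{\iota_e\phi}\wedge\Theta_e.
\end{equation}
This form has comass at most one for every $G_t$, by Proposition~\ref{prop:cap}(i) and Lemma~\ref{lem:lift}(i). For $\phi\in A^\circ$, we have $|\phi(e)|\le1+\varepsilon/2$. Proposition~\ref{prop:cap}(iii) then shows that the representative $\pi_e^*\Psi(\iota_e\phi)\wedge\Theta_e$ has comass at most $1+\varepsilon$. Both families of forms are bounded. We can therefore apply Proposition~\ref{prop:extension} with
\[
 \mathcal K=\{\phi:|\phi|=1\}\cup(1+\varepsilon)^{-1}A^\circ.
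\]
Let $g$ be the resulting metric, with the prescribed volume if $d\nmid n$. By \eqref{eq:calibration}, every $w\in B_g$ satisfies $\phi(w)\le1$ for all $\phi\in\mathcal K$. By convex duality, this is the second inclusion in \eqref{eq:sandwich}.

\smallskip
\emph{The lower inclusion.} Let $\xi\in A$ and $\phi=\langle\xi,\cdot\rangle$. By \eqref{eq:cover}, there is $e\in\mathcal E$ with $t=\phi(e)\in(a_*,1)$. Proposition~\ref{prop:cap}(ii) and Lemma~\ref{lem:lift}(ii) give a closed current on $Z_e$, of $G_t$-mass at most one, whose value on \eqref{eq:finalform} is one. Push it forward by the embedding in Proposition~\ref{prop:extension}(i). We obtain a closed current $T_\xi$ on $\T^n$ with
\[
 \Mass_g(T_\xi)\le1,\qquad\langle\xi,[T_\xi]\rangle=1.
\]
The first relation gives $[T_\xi]\in B_g\subset B$. The equality case of the Cauchy--Schwarz inequality then gives $[T_\xi]=\xi$. Hence $A\subset B_g$, and the first inclusion follows by convexity.

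\smallskip
\emph{Nonflatness.} If $g$ were flat, its isometries isotopic to the identity would act transitively on $\T^n$. Some such isometry would move $T_\xi$ to a current $T'$ with positive mass in $W$. Evaluating $T'$ on the representative of $\phi$ from Proposition~\ref{prop:extension}(ii) would give
\[
 1=\phi(\xi)<\Mass_g(T')\le1,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:answer}]
The Euclidean norm induced by $g_0$ on $\Lambda^d\R^n$ is rational. Apply Theorem~\ref{thm:general} with $A=G$, the set of unit simple vectors. Since $G\subset B_g\subset B$, we have $\|w\|_{\st,g}=|w|$ for every simple vector $w$. For $w=[T_P]$ this is \eqref{eq:hyp}. The estimate \eqref{eq:close} follows from \eqref{eq:sandwich} and \eqref{eq:flatball}. Taking for $g_0$ the cubic metric gives the corollary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
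Apply Theorem~\ref{thm:general} with $A=\partial B$.
\end{proof}

\begin{remark}
The volume cannot be arbitrary when $d$ divides $n$. In that case the fundamental cohomology class is a product of $n/d$ classes of degree $d$. By the duality between mass and comass \cite{Federer}, a lower bound on the stable norm gives representatives of these classes with controlled comass. Integrating their product bounds the volume from below.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BB} I. Babenko and F. Balacheff, \emph{Sur la forme de la boule unit\'e de la norme stable unidimensionnelle}, Manuscripta Math. \textbf{119} (2006), 347--358.

\bibitem{BK} I. Babenko and M. Katz, \emph{Systolic freedom of orientable manifolds}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{31} (1998), 787--809.

\bibitem{Bangert} V. Bangert, \emph{Geodesic rays, Busemann functions and monotone twist maps}, Calc. Var. Partial Differential Equations \textbf{2} (1994), 49--63.

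\bibitem{BI} D. Burago and S. Ivanov, \emph{On asymptotic volume of tori}, Geom. Funct. Anal. \textbf{5} (1995), 800--808.

\bibitem{CF} T. Church and B. Farb, \emph{Parametrized Abel--Jacobi maps and abelian cycles in the Torelli group}, J. Topol. \textbf{5} (2012), 15--38.

\bibitem{Federer} H. Federer, \emph{Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. \textbf{24} (1974), 351--407.

\bibitem{GH} P. Griffiths and J. Harris, \emph{Principles of Algebraic Geometry}, Wiley, 1978.

\bibitem{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem{Hatcher} A. Hatcher, \emph{Algebraic Topology}, Cambridge University Press, 2002.

\bibitem{Hedlund} G. A. Hedlund, \emph{Geodesics on a two-dimensional Riemannian manifold with periodic coefficients}, Ann. of Math. (2) \textbf{33} (1932), 719--739.

\bibitem{Jotz} M. Jotz, \emph{Hedlund metrics and the stable norm}, Differential Geom. Appl. \textbf{27} (2009), 543--550.

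\bibitem{KS} M. Katz and A. Suciu, \emph{Systolic freedom of loop space}, Geom. Funct. Anal. \textbf{11} (2001), 60--73.

\bibitem{MNS} F. C. Marques, A. Neves, and A. Sun, \emph{Rigidity and non-rigidity of the stable norm on $T^n$}, arXiv:2608.15376 (2026).

\bibitem{Nguyen} H. Nguyen, \emph{Minimal foliations, codimension-one stable norms, and a question of Bangert}, arXiv:2608.18428 (2026).

\bibitem{Sullivan} D. Sullivan, \emph{A homological characterization of foliations consisting of minimal surfaces}, Comment. Math. Helv. \textbf{54} (1979), 218--223.

\end{thebibliography}

\end{document}
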